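# Bounded homeomorphism groups and finite fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed connected manifold of dimension at least four. We prove that $\mathrm{Homeo}_0(M)$ is coarsely bounded if and only if $\pi_1(M)$ is finite. Boundedness was previously known only for spheres. The proof also shows that the diffeomorphism and homeomorphism groups of closed 4-manifolds have uniformly perfect identity components. In dimensions at least four, it determines which right-invariant $W^{s,p}$ metrics, $1<p<\infty$, give $\mathrm{Diff}_0(M)$ finite diameter.

## 1. Introduction

Throughout, $M$ is a closed connected manifold of dimension $n\ge2$, either smooth (DIFF) or topological (TOP). The group $G$ is $\mathrm{Diff}_0(M)$ or $\mathrm{Homeo}_0(M)$ accordingly. For open $U\subset M$, let $G(U)$ be the group of time-one maps of isotopies compactly supported in $U$. A *chart* is an open subset identified with $\mathbb R^n$ in the given category.

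We consider two word norms on $G$.

* For an open cover $\mathcal U$, the norm $|\cdot|_{\mathcal U}$ has generating set $\bigcup_{U\in\mathcal U}G(U)$.
* The conjugation-invariant norm $\nu$ has generating set $\bigcup_V G(V)$, where $V$ ranges over all charts.

### Previous results

Mann and Rosendal [MR] proved that $|\cdot|_{\mathcal U}$, for a finite cover by balls, gives the canonical quasi-isometry type of $\mathrm{Homeo}_0(M)$. This norm is bounded exactly when the group is *coarsely bounded*, meaning that every continuous isometric action has bounded orbits.

The group is coarsely bounded for spheres (Rosendal [R1]; Calegari–Freedman and de Cornulier [CF]). It is unbounded when $\pi_1(M)$ is infinite [CF, MR]. Rosendal's 2026 survey [R2, §8] says: "It is completely open what happens for other closed manifolds with finite fundamental group." One such case is negative: Böke's quasimorphisms [Bö], which build on [BHW], show that $\mathrm{Homeo}_0(\mathbb{RP}^2)$ is unbounded.

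The smaller norm $\nu$ is bounded on $\mathrm{Diff}_0(M)$ for spheres, for $n\ne2,4$, and for 4-manifolds without 2-handles (Burago–Ivanov–Polterovich [BIP], Tsuboi [T1, T2]; see [FRY]). This does not by itself bound $|\cdot|_{\mathcal U}$, since it also holds when $\pi_1(M)$ is infinite.

The right-invariant $W^{s,p}$ distance on $\mathrm{Diff}_0(M)$ vanishes when $s<1$ and $sp\le n$; see [JM]. Bauer and Maor [BM] asked when the diameter is finite. They proved that it is infinite if $(s-1)p\ge n$, and finite for spheres if $(s-1)p<1$.

### New results

**Theorem A.** *Let $n\ge4$, in DIFF or TOP. The norm $|\cdot|_{\mathcal U}$ is bounded for every open cover $\mathcal U$ if and only if $\pi_1(M)$ is finite. In particular, $\mathrm{Homeo}_0(M)$ is coarsely bounded if and only if $\pi_1(M)$ is finite.*

Vlamis [V] proved that the homeomorphisms supported in a standard ball form a bounded set for every left-invariant metric on $\mathrm{Homeo}_0(M)$. So for $n\geq4$ and finite $\pi_1(M)$, *every* isometric action of $\mathrm{Homeo}_0(M)$, continuous or not, has bounded orbits.

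**Theorem B.** *Let $n\ge4$, in DIFF or TOP, with any fundamental group. Then $\nu$ is bounded.*

An element of $G(V)$, for a chart $V$, is a product of at most two commutators [An, BIP]. Hence $G$ is uniformly perfect. Theorem B is known in the smooth cases listed above. I know of no published proof for general smooth 4-manifolds or general topological manifolds.

**Theorem C.** *Let $M$ be smooth, $s\ge0$ and $1<p<\infty$. Give $\mathrm{Diff}_0(M)$ the right-invariant $W^{s,p}$ distance.*

1. *If $sp\le n$, the diameter is finite for every $M$.*
2. *If $n/p<s<1+n/p$ and $n\ge4$, the diameter is finite if and only if $\pi_1(M)$ is finite.*
3. *In that same range with $n=2,3$, the diameter is finite for spheres. It is infinite for $\mathbb{RP}^2$ and whenever $\pi_1(M)$ is infinite.*

In particular, the $H^1$ diameter is always finite. The range $s\ge1+n/p$ is covered by [BM].

One class of manifolds remains undecided, both for coarse boundedness and in the middle Sobolev range: 3-manifolds with finite nontrivial fundamental group.

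### Method

The starting point is an idea of Cieślak, Siemianowski and Święch [CSS, §3]. They study the control problem for peakons, whose cost is induced by the right-invariant $H^1$ metric. They show that steering into the degenerate set, where particles collide, is cheap. They then estimate the value function by placing this cheap collapse before a given motion.

We use the same principle with a ball, a family of tubes, or an arc in place of two particles. We collapse the support of a transformation at bounded cost, perform the transformation on the collapsed set, and undo the collapse. Section 3 reduces the collapse of arbitrarily distorted balls to that of arcs. Section 4 collapses arcs when $\pi_1(M)$ is finite. Section 5 shows that boundedly many balls suffice.

## 2. Conventions and standard tools

Fix a metric on $M$. Give $G$ the $C^\infty$ topology in DIFF and the $C^0$ topology in TOP. An *arc* is an embedding $[0,1]\to M$ that lies in a chart and is a smooth embedding in its coordinates. We write $\mathbb B_R$ for the open Euclidean ball of radius $R$ about the origin.

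A *length function* is a symmetric subadditive map $\ell:G\to[0,\infty)$ with $\ell(1)=0$. Put $\ell(U)=\sup_{g\in G(U)}\ell(g)$. Call $\ell$ *locally bounded* if each point has a neighbourhood $U$ with $\ell(U)<\infty$. Every $|\cdot|_{\mathcal U}$ is locally bounded.

The collapse principle is the following inequality. If $g$ is the time-one map of an isotopy supported in a compact set $Z$, and $h\in G$ satisfies $h(Z)\subset U$, then
$$\ell(g)\le \ell(U)+2\ell(h).\tag{1}$$

We use the following standard results. For (F) and (E), see [Ba] in DIFF and [EK] in TOP.

**(F) Fragmentation.** $G(U)$ is generated by the groups $G(V)$, with $V$ in any given open cover of $U$. If charts $U_1,\dots,U_m$ cover $M$, then $G(U_1)\cdots G(U_m)$ is a neighbourhood of the identity.

**(E) Isotopy extension.** Let $f_t$ be an isotopy from the identity with support $Z$. Let $X$ be compact, and let $O$ be an open set containing every $f_t(X\cap Z)$. Then some isotopy compactly supported in $O$ agrees with $f_t$ near $X$.

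**(P) General position for curves.** Let $\beta_t$ be a homotopy of maps from a compact 1-manifold to a smooth manifold of dimension at least 4, with $\beta_0$ a smooth embedding. Then a smooth ambient isotopy carries $\beta_0$ arbitrarily close to $\beta_1$ in the uniform metric. It can be supported in any neighbourhood of the closure of the tracks of the moving points.

Three further results are needed only in TOP.

**(T1) Transversality** [KS, Q3, FQ §9.5]. Let $A,Y$ be locally flat submanifolds, closed as subsets, and let $Y$ have a normal bundle. Transversality means that $A\cap Y$ is locally flat in $Y$ and that, near $Y$, the set $A$ is the union of the fibres over $A\cap Y$. Suppose $A\cap Y$ is compact and transversality holds near a closed set $X$. Then an arbitrarily small ambient isotopy, compactly supported off $X$, makes $A$ transverse. (Smallness follows by applying the relative theorem successively on finitely many families of small disjoint sets.)

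**(T2) Taming** [Bi, Gl, Ru]. A locally flat embedding of a compact 1-manifold in a smooth manifold of dimension at least 3 can be made smooth by an arbitrarily small ambient isotopy. The isotopy can be supported near the part that is not already smooth.

**(T3) Handles** [KS, Q1]. Closed manifolds of dimension at least 5 have handle decompositions, with handles ordered by index. The complement of a point in a connected 4-manifold is smoothable.

We also need two elementary observations.

**Lemma 1.** *A compact subset of a finite disjoint union $O$ of charts lies in a single chart. In particular, $\nu(O)\le1$.*

*Proof.* Shrink the compact set towards the origin of each chart, and move these finitely many origins into one chart. Then pull that chart back. ∎

**Lemma 2.** *If $\ell$ is locally bounded, there are $\lambda,\sigma>0$ such that $\ell(O)\le\sigma$ whenever $O$ is a disjoint union of open sets of diameter less than $\lambda$.*

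*Proof.* Take a finite cover by sets $U_i$ with $\ell(U_i)<\infty$, and let $\lambda$ be a Lebesgue number. Assign each piece of $O$ to a $U_i$ containing it. This gives $G(O)\subset\prod_iG(U_i)$. ∎

## 3. From arcs to arbitrary charts

Say that $\ell$ is *bounded on arcs* if there is a constant $a$ such that every arc has a neighbourhood $T$ with $\ell(T)\le a$. The neighbourhood may be arbitrarily thin.

**Proposition 3.** *If $\ell$ is locally bounded and bounded on arcs, then every chart $V$ satisfies*
$$\ell(V)\le\sigma+2n^2(a+4\sigma).$$

*Proof.* Use coordinates $(y,t)\in\mathbb R^{n-1}\times\mathbb R$ on $V$. Let $h$ be the time-one map of $\chi(y)\xi(t)\partial_t$, where $\chi$ and $\xi$ are smooth and compactly supported. We claim that
$$\ell(h)\le n(a+4\sigma).\tag{2}$$

Let $J$ be a compact interval containing $\operatorname{supp}\xi$. Choose $\delta>0$ so that every coordinate cube of side $\delta$ meeting $\operatorname{supp}\chi\times J$ has diameter less than $\lambda$ in $M$.

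We use shifted grids, as in Kolmogorov's superposition theorem. For $j=1,\dots,n$, let $\Omega_j$ be the union of the open cubes of the grid with vertex set
$$\delta\big(\mathbb Z^{n-1}+\tfrac jn(1,\dots,1)\big).$$
Each coordinate of a point excludes it from at most one $\Omega_j$. Hence the $\Omega_j$ cover $\mathbb R^{n-1}$. By a partition of unity, write $\chi=\sum_j\chi_j$ with $\chi_j\in C_c^\infty(\Omega_j)$. The fields $\chi_j\xi\partial_t$ commute, so $h=h_1\cdots h_n$, where $h_j$ is the time-one map of the $j$-th field.

Fix $j$, and consider the finitely many cubes $D$ of $\Omega_j$ that meet $\operatorname{supp}\chi_j$. Let $y_D$ be the centre of $D$. The parallel segments $\{y_D\}\times J$ all lie on one smooth arc in $V$. So their union has a neighbourhood $T$ with $\ell(T)\le a$.

Choose a vector field $Z(y)$, compactly supported in the union of these cubes, whose flow contracts $D\cap\operatorname{supp}\chi_j$ towards $y_D$. Choose smooth functions $\eta_1,\eta_2$ with $\eta_1+\eta_2=1$ on $J$, each compactly supported in a disjoint union of open intervals of length $\delta$ meeting $J$.

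Let $e_i$ be the time-$\tau$ map of $\eta_i(t)Z(y)$. Lemma 2 gives $\ell(e_i)\le\sigma$ for every $\tau$. The two fields commute, and their sum is $Z$ for $t\in J$. Hence, for large $\tau$,
$$e_1e_2(\operatorname{supp}\chi_j\times J)\subset T.$$
By (1), $\ell(h_j)\le a+4\sigma$. This proves (2).

Now let $g\in G(V)$, with isotopy supported in $[-R,R]^n$. A product of $n$ maps of the type in (2), one for each coordinate direction, carries this cube into an arbitrarily small neighbourhood of the origin. Apply (1) and Lemma 2. ∎

## 4. Collapsing arcs

**Proposition 4.** *If $n\ge4$ and $\pi_1(M)$ is finite, then every locally bounded length function is bounded on arcs.*

*Proof.* Cover $M$ by charts $U_1,\dots,U_m$ with $\ell(U_i)\le b<\infty$. Say that paths $\alpha,\alpha':[0,1]\to M$ differ by an *$i$-move* if there is a compact $E\subset U_i$ such that, for each $s$, either $\alpha(s)=\alpha'(s)$ or both points lie in $E$. Closures of sets of paths refer to the uniform metric.

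**Step 1. There is $\varepsilon>0$ such that any two $\varepsilon$-close paths differ by at most $m$ moves.**

Choose continuous $\rho_i:M\to[0,1]$, compactly supported in $U_i$, with $\max_i\rho_i\equiv1$. Put $\alpha_0=\alpha$. When $\alpha'(s)\in\operatorname{supp}\rho_i$, define, in the coordinates of $U_i$,
$$\alpha_i(s)=\big(1-\rho_i(\alpha'(s))\big)\alpha_{i-1}(s)+\rho_i(\alpha'(s))\,\alpha'(s).$$
Otherwise put $\alpha_i(s)=\alpha_{i-1}(s)$.

By induction on $i$, the distance from $\alpha_i$ to $\alpha'$ tends to zero with $\varepsilon$, uniformly in the paths. So for small $\varepsilon$ the formulas make sense and define $i$-moves. For each $s$, some $\rho_i(\alpha'(s))$ equals 1. Therefore $\alpha_m=\alpha'$.

**Step 2. There is $K$ such that every path differs from a constant path by at most $K$ moves.**

The universal cover $\widetilde M$ is compact. Cover it by finitely many path-connected open sets whose projections have diameter less than $\varepsilon/3$. Let $\Gamma$ be the finite graph with a vertex for each set and an edge for each intersecting pair. Define $\iota:\Gamma\to\widetilde M$ by sending each vertex into its set, and each edge into the union of its two sets. Let $\bar\iota:\Gamma\to M$ be the projection of $\iota$.

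By lifting and subdividing, every path in $M$ is $\varepsilon$-close to $\bar\iota\circ c$ for some path $c$ in $\Gamma$. Since $\widetilde M$ is simply connected, $\bar\iota$ is null-homotopic. Fix one null-homotopy and divide it into finitely many $\varepsilon$-small steps. Composing with $c$ and applying Step 1 gives a bound independent of $c$.

**Step 3. Let $\mathcal A$ be a set of arcs. If $\alpha\in\overline{\mathcal A}$ and $\alpha'$ differs from $\alpha$ by an $i$-move, then $\alpha'\in\overline{G(U_i)\mathcal A}$.**

Work in $U_i=\mathbb R^n$, with $E\subset\mathbb B_R$. Choose a finite union $P$ of closed intervals with
$$\alpha^{-1}(\overline{\mathbb B}_{R+2})\subset P\subset\alpha^{-1}(U_i).$$
Take $\beta\in\mathcal A$ very close to $\alpha$. Then $\beta(P)\subset U_i$, we have $|\beta-\alpha|<1/2$ on $P$, and $\beta([0,1]\setminus P)$ misses $\mathbb B_{R+3/2}$. In TOP, use (T2) to make $\beta|_P$ smooth by an arbitrarily small element of $G(U_i)$.

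The moving points of the homotopy $\beta+t(\alpha'-\alpha)$ on $P$ stay in a compact subset of $\mathbb B_{R+1}$. By (P), some $g\in G(\mathbb B_{R+1})$ carries $\beta|_P$ arbitrarily close to $\beta+\alpha'-\alpha$. It fixes the rest of $\beta$. Thus $g\beta$ can be made arbitrarily close to $\alpha'$.

**Conclusion.** Let $\gamma$ be an arc. By Steps 2 and 3, a constant path lies in the closure of $\{g\gamma:\ell(g)\le Kb\}$. So one of these arcs $g\gamma$ lies in some $U_i$. The neighbourhood $T=g^{-1}(U_i)$ of $\gamma$ satisfies $\ell(T)\le(2K+1)b$. ∎

## 5. Proof of Theorem B

In this section $n\ge4$. Fix a cover of $M$ by $m$ charts. By (F), $\nu\le m$ near the identity. Following Tsuboi, we use a handle decomposition.

### 5.1 Handles below the middle dimension

This part uses the displacement trick of [BIP].

**Lemma 5.** *Let $X\subset M$ be a compact $n$-dimensional handlebody whose handles have index less than $n/2$. Then $\nu(\operatorname{int}X)\le2m+1$.*

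*Proof.* We begin with a general position statement. Let $X'$ be such a handlebody, with bicollared boundary, in an $n$-manifold $N$. Then a compactly supported isotopy of $N$ moves $X'$ off $P$ in each of two cases:

1. $P$ is a submanifold of dimension less than $n/2$, closed as a subset and with a normal bundle;
2. $P$ is another such handlebody.

Argue by induction on the number of handles. Write $X'$ as $X_0$ together with its last handle, and assume $X_0\cap P=\varnothing$. Within $N\setminus X_0$, move the core of the last handle off $P$. In case 1 this is transversality. In case 2 it follows from case 1, applied to $P$ and the open core. Finally, shrink $X'$ into a small neighbourhood of the union of $X_0$ and the core.

Now let $g\in G(\operatorname{int}X)$. Its isotopy is supported in a copy $X'$ of $X$ obtained by removing a collar. Move $X'$ off itself within $\operatorname{int}X$. This conjugates $g$ into $G(\partial X\times\mathbb R)$, where $\partial X\times\mathbb R$ is the open collar.

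Let $F$ be a short-time map of a nonzero compactly supported flow in the $\mathbb R$ coordinate, so that $\nu(F)\le m$. Choose a thin slab $\Sigma=\partial X\times(c,c')$ whose iterates $F^i(\Sigma)$ are pairwise disjoint. After another conjugation, $g\in G(\Sigma)$. By (F), $g=g_1\cdots g_r$, with $g_i\in G(V_i)$ for charts $V_i\subset\Sigma$. Set
$$h_i=g_{i+1}\cdots g_r,\qquad Q=\prod_{i=0}^{r-1}F^ih_iF^{-i},\qquad D=\prod_{i=1}^rF^ig_iF^{-i}.$$
Maps supported in different slabs commute, and $h_{i-1}=g_ih_i$. Hence $FQF^{-1}=Dg^{-1}Q$, that is,
$$g^{-1}=D^{-1}F\,(QF^{-1}Q^{-1}).$$
Lemma 1 gives $\nu(D)\le1$, so $\nu(g)\le 2m+1$. ∎

### 5.2 The remaining handles

The next lemma adapts the classical observation that finger moves can be performed before Whitney moves [Q2, FQ].

**Lemma 6.** *Write $n=k+d$ with $k\ge d\ge0$. Let $W\subset M$ be open. Let $H\subset W$ be a finite disjoint union of charts $\mathbb R^k\times\mathbb R^d$, such that $E\times\mathbb R^d$ is closed in $W$ for every compact $E\subset\mathbb R^k$. Fix $u\in\mathbb R^k\setminus\{0\}$. Let $C$ and $B$ be the unions, over these charts, of $\{0\}\times\mathbb R^d$ and $\{u\}\times\mathbb R^d$. Then*
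$$\nu(W)\le\nu(W\setminus B)+\nu(W\setminus C)+m+4.$$

*Proof.* All isotopies in this proof are compactly supported in $W$.

**Step 1. Stabilizers.**

Let $S_B$ be the group of time-one maps of isotopies preserving $B$ setwise, and define $S_C$ likewise. By (E), $S_B\subset G(H)\,G(W\setminus B)$. Lemma 1 then gives
$$\sup_{S_B}\nu\le1+\nu(W\setminus B),\qquad \sup_{S_C}\nu\le1+\nu(W\setminus C).\tag{3}$$

For $g\in G(W)$, put $A_g=g(C)$. Write $g\approx g'$ if $g'\in S_B\,g\,S_C$. Let $P_g$ be the group of time-one maps of isotopies preserving both $A_g$ and $B$. For $h\in P_g$ and $e\in G(W)$,
$$heh^{-1}g=h\,(eg)\,(g^{-1}h^{-1}g)\approx eg.\tag{4}$$

**Step 2. Finger moves.**

Suppose first that $n\in\{2d,2d+1\}$. Then $d\ge2$.

A *site for $g$* is an open set $O\subset W$, with coordinates identifying it with a round ball, together with a compact *spine* $\Delta\subset O$. We require the following.

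* $A_g$ and $B$ are smooth in these coordinates.
* $\Delta$ is a convex set of dimension at most 2, meeting $A_g\cup B$ in a set of dimension at most 1.
* Let $O^*\subseteq O$ be any concentric ball of radius sufficiently close to that of $O$. Every compact subset of $O^*$ can be moved into any neighbourhood of $\Delta$ by an isotopy compactly supported in $O^*$ that preserves $A_g$ and $B$.

It is an *arc site* if $\Delta$ is a segment from $A_g\setminus B$ to $B\setminus A_g$ whose interior misses both submanifolds.

A *finger move at $g$* is a pair $(e,O)$, with $e\in G(O)$, such that $O$ is an arc site for $g$ and, in the same coordinates, a site for $eg$. The two spines may differ. This notion depends on $g$ only through $A_g\cap O$. It is preserved when the radius of $O$ is decreased slightly, and under transport by $P_g$.

Write $g\rightsquigarrow g'$ if $g'\approx e_1\cdots e_rg$ for finger moves $(e_i,O_i)$ at $g$ with pairwise disjoint sites. We allow $r=0$. Transport by $S_B$ shows that this relation depends only on the $\approx$-classes.

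*Separation claim.* Let $O_i$ be finitely many disjoint sites for $g$, and let $O_j'$ be finitely many disjoint arc sites for $g$. After decreasing all radii by arbitrarily small amounts, there is $h\in P_g$ such that every $h(O_j')$ misses every $O_i$.

To prove this, let $\Delta$ be the union of the spines of the $O_i$. Since $d\ge2$, its intersections with $A_g$ and $B$ are nowhere dense in those submanifolds. Inside $O_j'$, slide the endpoints of the spine $\Delta_j'$ along $A_g$ and $B$ so that they miss $\Delta$.

The remaining intersections with $\Delta$ lie in the interior of a compact subarc disjoint from $A_g\cup B$. This subarc has a ball neighbourhood in $O_j'\setminus(A_g\cup B)$. The closed set $\Delta$ has topological dimension at most $2\le n-2$, so it does not separate that ball [HW, Theorem IV.4]. The subarc is therefore homotopic in the ball, relative to its ends, to a path missing $\Delta$. By (P), an isotopy in the ball moves it off $\Delta$.

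Combining this with the shrinking property of sites, we obtain $h_1\in P_g$ that moves the closures of the slightly smaller $O_j'$ off $\Delta$. Next choose $h_2\in P_g$ that moves the slightly smaller $O_i$ so close to $\Delta$ that they miss these images. Then $h=h_2^{-1}h_1$ proves the claim.

The claim has two consequences.

*Confluence.* Suppose $g\rightsquigarrow g_1$ and $g\rightsquigarrow g_2$. By the claim and (4), we may assume that the two collections of finger moves have disjoint sites. Performing both collections gives $g_3$ with $g_1\rightsquigarrow g_3$ and $g_2\rightsquigarrow g_3$.

*Transitivity.* Suppose $g\rightsquigarrow g_1\rightsquigarrow g_2$. We may assume $g_1=e_1\cdots e_rg$. The sites $O_i$ of these moves are also sites for $g_1$. By the claim and (4), applied at $g_1$, we may make the sites of the second collection disjoint from the $O_i$. The second collection then consists of finger moves at $g$, so $g\rightsquigarrow g_2$.

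It follows that
$$g\sim g'\quad\Longleftrightarrow\quad g\rightsquigarrow g''\text{ and }g'\rightsquigarrow g''\text{ for some }g''$$
is an equivalence relation. If $2d+1<n$, we simply define $\sim$ to be $\approx$.

If $g\sim1$, then $eg\in S_B\,e'\,S_C$, where $\nu(e),\nu(e')\le1$ by Lemma 1. Thus (3) gives
$$g\sim1\quad\Longrightarrow\quad\nu(g)\le\nu(W\setminus B)+\nu(W\setminus C)+4.\tag{5}$$
It remains to show that such elements $g$ are dense in $G(W)$.

**Step 3. Generic smooth isotopies preserve the $\sim$-class.**

From now on, smoothness refers to the coordinates of $H$. Let $f_t$ be a smooth isotopy compactly supported in $H$. Put $g_t=f_tg$ and $A_t=A_{g_t}$. Suppose that each $A_t$ is smooth near $B$, and that $A_0$ is transverse to $B$.

*Transverse families.* Suppose first that every $A_t$ is transverse to $B$. By a partition of unity, the generating field of $f_t$ splits as $a_t+b_t$. Here $b_t$ is tangent to $B$, while $a_t$ is supported near $B$ and tangent to $A_t$.

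Let $s_t$ be the flow of $b_t$, so $s_t\in S_B$. The isotopy $f_t^{-1}s_t$ is generated by $-f_t^*a_t$, so it preserves $A_0$. Hence $g_t\approx g$.

*Singular times.* In general, apply Thom transversality. After a $C^\infty$-small perturbation of $f_t$, transversality fails at only finitely many interior times, at one point each. If $2d+1<n$, there are no such times. If $n=2d+1$, each is a transverse crossing of $B$ by the track of $A_t$. If $n=2d$, each is a nondegenerate critical point of the time function on the transversely cut out curve $\{(p,t):p\in A_t\cap B\}$.

For $n=2d$, choose coordinates $(x,y,z,w)\in\mathbb R\times\mathbb R\times\mathbb R^{d-1}\times\mathbb R^{d-1}$ near such a point in which
$$B=\{y=0,\ w=0\},\qquad A_t=\{z=\zeta_t(x,w),\ y=q_t(x,w)\}.$$
Replace $z$ by $z-\zeta_t(x,w)$, and $y$ by $y-q_t(x,w)+q_t(x,0)$. Apply the Morse lemma with a parameter to $q_t(x,0)$, and change the sign of $y$ if necessary. After reparametrizing time, possibly reversing it, we obtain
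$$B=\{y=0,\ w=0\},\qquad A_\tau=\{z=0,\ y=x^2-\tau\}.\tag{6}$$
For $n=2d+1$ the same form holds, with $z,w\in\mathbb R^d$ and with $x$ omitted here and below.

These time-dependent coordinate changes preserve $B$. Cutting off their generating fields realizes them locally by elements of $S_B$. We may therefore assume that (6) holds in fixed coordinates near the closure of a ball $O=\mathbb B_{4r}$.

Choose $\chi\in C_c^\infty(\mathbb B_{3r})$ equal to 1 on $\mathbb B_{2r}$. For $|\tau|\le\varepsilon$, let $e_\tau$ be the time-$(\tau+\varepsilon)$ map of $-\chi\partial_y$. For small $\varepsilon$, the following hold.

* In $\mathbb B_r$, the submanifold $e_\tau^{-1}(A_\tau)$ equals $A_{-\varepsilon}$, which misses $B$.
* On the shell $r/2\le|p|\le4r$, both $A_\tau$ and $e_\tau^{-1}(A_\tau)$ are $C^\infty$-close to the model with $\tau=0$. So they miss $B$ there, and $|p|^2$ has no critical points on them there.

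The family $e_\tau^{-1}(A_\tau)$ is thus always transverse to $B$. Consequently
$$\hat g:=e_\varepsilon^{-1}g_\varepsilon\approx g_{-\varepsilon}.$$
We check that $(e_\varepsilon,O)$ is a finger move at $\hat g$. Take as spines for $\hat g$ and $g_\varepsilon$, respectively,
$$\Delta_-=\{x=z=w=0,\ 0\le y\le\varepsilon\},\qquad \Delta_+=\{z=w=0,\ x^2-\varepsilon\le y\le0\}.$$
Only the shrinking property needs proof.

Let $A$ denote $A_{\hat g}$ or $A_{g_\varepsilon}$. Suppose that, on a compact region $\{c_1\le\rho\le c_2\}$, the submanifolds $A$ and $B$ are disjoint and the $C^1$ functions $\rho$, $\rho|_A$, $\rho|_B$ have no critical points. A partition of unity gives a smooth field, supported near the region and tangent to $A$ and $B$, along which $\rho$ strictly decreases on the region. Its flow moves $\{\rho\le c_2\}$ into $\{\rho<c_1\}$.

Apply this first to $\rho=|p|^2$, to move a given compact set into $\mathbb B_{r/2}$. Then apply it to $\rho=\operatorname{dist}(p,\Delta_\pm)^2$. For small $\varepsilon$, the set $\{\rho\le r^2/4\}$ contains $\mathbb B_{r/2}$ and lies in $\mathbb B_r$.

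In that set, $A\cap B\subset\Delta_\pm$. The functions $\rho$ and $\rho|_B$ are convex with minimum zero, so they have no critical points off $\Delta_\pm$. For $\Delta_-$ we have $\rho|_A=x^2+x^4+|w|^2$. For $\Delta_+$ we have
$$\rho|_A=|w|^2+(|x|-\sqrt\varepsilon)_+^2+(x^2-\varepsilon)_+^2 .$$
Neither function has a critical point where it is positive. This proves the shrinking property.

Hence $g_{-\varepsilon}\sim g_\varepsilon$ at every singular time. The perturbed isotopy therefore satisfies $f_1g\sim g$.

**Step 4. Density.**

Call $g$ *good* if $g\sim1$ and $A_g$ is smooth near $B$ and transverse to $B$. The identity is good.

Since $k\ge2$, there is a round circle in $\mathbb R^k\setminus\{0\}$ through $u$. Let $Y\supset B$ be the union of its products with $\mathbb R^d$ in the charts of $H$. Then $Y$ is closed in $W$ and misses $C$. In particular, $A_g\cap Y$ is always compact.

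Call a smooth isotopy *special* if it is compactly supported in $H$ and preserves $Y$. Each point of $B$ has a neighbourhood that a special isotopy moves off $B$. So by (F), the group $G(W)$ is generated by $G(W\setminus B)$ and the time-one maps of special isotopies. It suffices to prove that $fg$ is a limit of good elements whenever $g$ is good and $f$ is one of these generators.

If $f\in G(W\setminus B)$, then $fg$ is itself good. So let $f=f_1$ for a special isotopy $f_t$.

In TOP, we first make $A_g$ smooth near $Y$. Choose a trivialized smooth tubular neighbourhood of $Y$ such that $A_g$ is a union of fibres near the finite set $A_g\cap B$. By (T1), a small isotopy supported off $B$ makes $A_g$ transverse to $Y$.

The intersection has dimension $2d+1-n\le1$. If it is empty or finite, $A_g$ is now smooth near $Y$. Otherwise it is a compact locally flat 1-manifold, smooth near $B$, and $\dim Y=d+1\ge3$. Smooth it by (T2), using a small isotopy of $Y$ supported off $B$. Extend this isotopy to the tubular neighbourhood as a product near $Y$, and damp it out further away. Again $A_g$ becomes smooth near $Y$.

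These changes multiply $g$ by an arbitrarily small element of $G(W\setminus B)$, so $g$ remains good.

Now $f_t^{-1}(B)\subset Y$ for all $t$. Hence $f_t(A_g)$ is smooth near $B$, and this persists under small smooth perturbations of $f_t$. Step 3 gives good elements arbitrarily close to $fg$.

Good elements are therefore dense in $G(W)$. Since $\nu\le m$ near the identity, (5) proves the lemma. ∎

### 5.3 Conclusion

Let $X\subset M$ be a compact codimension-zero submanifold with a handle decomposition. Let $X_k$ be the union of the handles of index at most $k$. Lemma 5 bounds $\nu(\operatorname{int}X_k)$ for $k<n/2$.

For $k\ge n/2$, apply Lemma 6 with $W=\operatorname{int}X_k$ and $H$ the union of the open $k$-handles. Then $B$ and $C$ are systems of cocores. A compact subset of $W$ missing either system can be pushed radially out of the $k$-handles and into $\operatorname{int}X_{k-1}$. Conjugation invariance of $\nu$ gives
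$$\nu(\operatorname{int}X_k)\le2\nu(\operatorname{int}X_{k-1})+m+4 .$$
Thus $\nu(\operatorname{int}X)\le c(n,m)$, with a constant independent of $X$. Taking $X=M$ proves Theorem B in DIFF, and in TOP for $n\ge5$.

Finally, let $M$ be a topological 4-manifold and $q\in M$. By (T3), every compact subset of $M\setminus\{q\}$ lies in the interior of a compact submanifold with a handle decomposition. So $\nu(M\setminus\{q\})\le c(4,m)$. Apply Lemma 6 once more, with $W=M$ and $d=0$. ∎

## 6. Proof of Theorem A

Suppose $\pi_1(M)$ is finite, and let $\ell$ be any locally bounded length function. By Propositions 4 and 3, $\ell(V)$ is bounded uniformly over all charts $V$. By Theorem B,
$$\sup_G\ell\le\Big(\sup_G\nu\Big)\Big(\sup_V\ell(V)\Big)<\infty.\tag{7}$$
This applies in particular to $\ell=|\cdot|_{\mathcal U}$.

The converse in TOP is in [MR]. We recall the argument in DIFF, for all $n\ge2$, because it is needed below. Lift a Riemannian metric to $\widetilde M$ and set
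$$L(g)=\inf_{\tilde g}\ \sup_{z\in\widetilde M}\tilde d(\tilde gz,z),$$
where $\tilde g$ ranges over the lifts of $g$. This is a length function, and $L\le|\cdot|_{\mathcal U}$ for a cover by sufficiently small balls.

Fix distinct points $x,y\in M$, with lifts $\tilde x,\tilde y$. The distance $\tilde d(\tilde g\tilde x,\tilde g\tilde y)$ is independent of the lift $\tilde g$, and is at most $\tilde d(\tilde x,\tilde y)+2L(g)$. If $\pi_1(M)$ is infinite, this distance can be made arbitrarily large by pushing $y$ along a path that avoids $x$, while keeping $x$ fixed. Hence $L$ is unbounded. ∎

## 7. Proof of Theorem C

Let
$$\ell(g)=\inf\int_0^1\|u_t\|_{W^{s,p}}\,dt,$$
where the infimum is over smooth time-dependent vector fields with time-one map $g$. The diameter in question is $\sup_G\ell$. For fields supported in a fixed compact part of a chart, the norm is equivalent to the Euclidean one. Put $\theta=1+n/p-s$. In all cases of the theorem, $\theta>0$.

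The next lemma is the direct analogue of the cheap collision in [CSS]. It is combined with a rescaling argument as in [BM].

**Lemma 7.** *In a fixed chart, $\ell(\mathbb B_R)\le cR^\theta$ for $R\le1$. In particular, $\ell$ is locally bounded.*

*Proof.* For $0<r\le1$, scaling gives
$$\|v(\cdot/r)\|_{W^{s,p}}\le c\,r^{\theta-1}\|v\|_{W^{s,p}}.$$
Take a smooth field $X$, compactly supported in $\mathbb B_2$, with $X(x)=x$ on $\overline{\mathbb B}_1$. Let $r(t)$ decrease from $R$ to $r_0>0$. The flow of
$$u_t(x)=r'(t)\,X(x/r(t))$$
acts on $\mathbb B_R$ as multiplication by $r(t)/R$. Its length is at most $c\int_0^Rr^{\theta-1}dr$, independently of $r_0$.

Its time-one map conjugates a given $g\in G(\mathbb B_R)$ to a rescaled copy. Rescaling an isotopy for $g$ shows that this copy has length at most $c(g)\,r_0^\theta$. Let $r_0\to0$. ∎

The following lemma uses a travelling bump, in the spirit of Michor and Mumford [MM].

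**Lemma 8.** *If $sp\le n$, every arc has neighbourhoods $T$ with $\ell(T)$ arbitrarily small.*

*Proof.* Choose a chart in which the arc is $[0,1]e_1$. Since $p>1$ and $sp\le n$, the space $W^{s,p}$ does not embed in $L^\infty$. So for every $\rho>0$ there is $\chi\in C_c^\infty(\mathbb B_\rho)$ with $\chi(0)=1$ and arbitrarily small norm.

The flow of $\chi(x-te_1)e_1$, for $0\le t\le1$, has arbitrarily small length. It preserves the first axis and its order, takes $0$ to $e_1$, and fixes $(1+\rho)e_1$. Hence it carries the arc into $[1,1+\rho]e_1$. Apply (1) and Lemma 7 near $e_1$. ∎

**Part 1 for $n\ge3$.** Lemmas 7 and 8 and Proposition 3 give a constant $b$ with $\ell(V)\le b$ for every chart $V$. The norm $\nu$ is bounded by Theorem B for $n\ge4$, and by [BIP, T1] for $n=3$. Inequality (7) finishes the proof.

**Part 1 for $n=2$.** Here $\nu$ may be unbounded, but we still have the constant $b$. Choose a handle decomposition with one 0-handle and one 2-handle $D$. Let $q$ be the centre of $D$, and let $D'$ be a chart containing $D$.

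Given an isotopy $g_t$, the travelling bumps of Lemma 8 give an isotopy $k_t$ of length at most 1 with $k_t(q)=g_t(q)$. By (E),
$$k_1^{-1}g_1\in G(D')\,G(M\setminus\{q\}).$$
Every element of $G(M\setminus\{q\})$ is conjugate, by an element of $G(D')$, to an element of $G(W)$, where $W=M\setminus D$. So it suffices to bound $\ell(W)$.

Let $H$ be the union of the open 1-handles, each written as $\mathbb R\times\mathbb R$ with core $\mathbb R\times\{0\}$. Let $V$ be $W$ minus the strips $[-1,1]\times\mathbb R$. The closure of $V$ is a disc, so it lies in a chart $V'$.

By (F), each $g\in G(W)$ is a product of some number $N$ of elements of $G(V)\cup G(H)$. Choose $R$ so that the isotopies of the factors in $G(H)$ are supported in the squares $[-R,R]^2$.

By Lemma 7, some $h\in G(V')$ satisfies $\ell(h(V))<1/N$. By Lemma 8, the union of the disjoint arcs $h([-R,R]\times\{0\})$ has a neighbourhood $T$ with $\ell(T)<1/N$. Choose $h'\in G(H)$ that preserves the first coordinate and squeezes the squares into $h^{-1}(T)$. Then $h'(V)=V$.

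After conjugation by $hh'$, each of the $N$ factors has length less than $1/N$. Also $\ell(h),\ell(h')\le b$, using Lemma 1 for $h'$. Hence $\ell(g)\le1+4b$.

**Parts 2 and 3.** Now $W^{s,p}$ embeds in $L^\infty$, so $L\le c\,\ell$. By Section 6, the diameter is infinite whenever $\pi_1(M)$ is infinite. If $\pi_1(M)$ is finite and $n\ge4$, Lemma 7 and (7) show that it is finite.

Let $M$ be $S^2$ or $S^3$. Fix a chart $V$ with $\ell(V)<\infty$ and a closed round disc $D\subset V$. Any arc can be moved off $D$ by an element of $G(V)$. One fixed element of $G$ then carries $M\setminus D$ into $V$. So $\ell$ is bounded on arcs. Proposition 3 and the boundedness of $\nu$ for spheres [BIP] show that the diameter is finite.

Finally, suppose the diameter were finite for $\mathbb{RP}^2$. By subdividing paths, every element of $\mathrm{Diff}_0(\mathbb{RP}^2)$ would be a product of boundedly many elements of any given $C^0$ neighbourhood of the identity. Diffeomorphisms are $C^0$-dense among surface homeomorphisms. So (F) would make the fragmentation norm of $\mathrm{Homeo}_0(\mathbb{RP}^2)$ bounded, contradicting [Bö]. ∎
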